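\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\I}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\PP}{\mathbb P}
\newcommand{\ddc}{\mathrm{dd^c}}
\DeclareMathOperator{\PSH}{PSH}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}

\title[Direct images of $\I$-good metrics]{Direct images of $\I$-good metrics and Chern--Weil formulae}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $\I$-good singularities are preserved by direct images under arbitrary surjective morphisms of projective manifolds. This covers the $L^2$ metrics on adjoint direct images, the relative Bergman kernel metrics and the metrics on pluricanonical direct images. Relative K\"ahler--Einstein metrics are shown to be $\I$-good as well. Consequently, the Chern numbers of all these metrics are intersection numbers of b-divisors. The main tool is a class of functions, stable under fibre integration, whose quasi-plurisubharmonic members are exactly the $\I$-good ones. We also prove that a holomorphic vector bundle with a smooth Griffiths positive metric on a quasi-projective manifold is compactifiable if and only if it has finite degree.
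\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper concerns the range of validity of the Chern--Weil formula for singular Hermitian vector bundles. The formula has two hypotheses, $\I$-goodness and compactifiability, and we devote one part of the paper to each.

\subsection{Background}

Mumford \cite{Mum77} proved that the Chern forms of an automorphic vector bundle compute the Chern classes of its canonical extension. Koll\'ar \cite{Kol87} obtained the corresponding result for Hodge bundles. For more singular metrics, one compactification no longer suffices. Botero--Burgos Gil--Holmes--de Jong \cite{BBGHdJ} treated toroidal metrics on line bundles by means of b-divisors, and Xia \cite{Xia22} proved the general formula
\begin{equation}\label{eq:CW}
\int_Y P(c_i(\hat E_j))=\int_{\mathfrak Y}P(\mathbf c_i(\hat E_j))
\end{equation}
for Griffiths positive bundles $\hat E_j$ with $\I$-good singularities on a projective manifold $Y$. The left-hand side is a non-pluripolar integral. The right-hand side is an algebraic intersection number on the Riemann--Zariski space $\mathfrak Y$.

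For a line bundle of positive mass, $\I$-goodness is equivalent to \eqref{eq:CW}. To apply the formula, one therefore needs an independent way of checking this condition. The expectation expressed in \cite{Xia22} is that the metrics arising in moduli problems satisfy it. The principal source of Griffiths positive metrics in such problems is the theory of direct images of Berndtsson--P\u aun \cite{BP08}, P\u aun--Takayama \cite{PT18} and Hacon--Popa--Schnell \cite{HPS18}.

\begin{question}\label{q:main}
Are the canonical metrics on direct images $\I$-good? Can the compactifiability of a Hermitian bundle on a quasi-projective manifold be read off from its curvature?
\end{question}

We answer both questions affirmatively.

\subsection{Main results in Part \ref{part:1}}

Let $f\colon X\to Y$ be a surjective morphism of projective manifolds, and let $\hat L=(L,h)$ be a line bundle on $X$ with a plurisubharmonic (psh) metric. Nothing is assumed about the singular fibres of $f$, and $h$ may be singular on every fibre.

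\begin{theorem}[Theorems \ref{thm:L2}, \ref{thm:NS} and \ref{thm:KE}]\label{thm:A}
Assume that $\hat L$ is $\I$-good. Then the following metrics are $\I$-good.
\begin{enumerate}
\item The $L^2$ metric on $f_*(K_{X/Y}\otimes L\otimes\I(h))$.
\item The relative $m$-Bergman kernel metric on $K_{X/Y}^m\otimes L$ and the P\u aun--Takayama metric on $f_*(K_{X/Y}^m\otimes L)$, if $h^{1/m}$ is locally integrable on almost every fibre.
\item The relative K\"ahler--Einstein metric on $K_{X/Y}$, if the general fibre is connected and of general type.
\end{enumerate}
\end{theorem}

The direct images are assumed to be non-zero, and are regarded as vector bundles on a modification of $Y$.

\begin{corollary}[Corollary \ref{cor:CW}]
Formula \eqref{eq:CW} holds for the direct images in Theorem \ref{thm:A}, and their Chern numbers depend on $h$ only through its Lelong numbers on modifications of $X$. If $h$ has analytic singularities, these Chern numbers are rational. In particular, all mixed Chern numbers of the P\u aun--Takayama metrics on the sheaves $f_*K_{X/Y}^m$ are rational.
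\end{corollary}

Earlier results on the singularities of these metrics concern Hodge metrics \cite{Kol87}, one-parameter degenerations \cite{Tak16,BJ17}, or metric nefness for weakly semistable morphisms \cite{FT26}. The computation for algebraic densities in Proposition \ref{prop:modelint} is of the same kind as the asymptotic expansions in that literature. The new step is the passage to arbitrary $\I$-good metrics, whose polar sets may be Zariski dense and cannot be resolved.

\subsection{Main results in Part \ref{part:2}}

\begin{theorem}[Theorem \ref{thm:GAGA}]\label{thm:B}
Let $U$ be a dense Zariski open subset of a projective manifold $(X,\omega)$ of dimension $n$. Let $\hat E$ be a holomorphic vector bundle on $U$ with a smooth Griffiths positive metric. Then $\hat E$ is compactifiable if and only if
\[
\int_U c_1(\hat E)\wedge\omega^{n-1}<\infty.
\]
All compactifications induce the same algebraic structure on $E$.
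\end{theorem}

The bundle is not assumed to be algebraic, and no pointwise upper bound on its curvature is imposed. The theorem follows from a local extension theorem for vector bundles, Theorem \ref{thm:ext}. Its antecedents are Skoda's extension theorem for currents \cite{Sko82}, the extension theorems for positive bundles of Shiffman \cite{Shi72} and Siu \cite{Siu72}, and the study of bundles with curvature growth conditions by Cornalba--Griffiths \cite{CG75}. The idea of building the extension from $L^2$ sections comes from these works.

\subsection{Auxiliary results in pluripotential theory}

A function $u$ will be called \emph{tame} if, for each $\epsilon>0$, one has $|u-v|\le-\epsilon\rho$ for some function $v$ with algebraic zeros and poles and some $\omega$-psh function $\rho$. This is modelled on the boundary topology of Yuan--Zhang \cite{YZ}, with the Green function of a fixed boundary divisor replaced by a varying $\omega$-psh function. Tameness requires no positivity of $u$.

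\begin{theorem}[Theorems \ref{thm:tame} and \ref{thm:int}]
A quasi-psh function is $\I$-good if and only if it is tame. If $u$ is tame on $X$ and $e^u$ is in $L^p$ on almost every fibre of $f$ for some $p>1$, then $y\mapsto\log\int_{X_y}e^u$ is tame on $Y$.
\end{theorem}

That $\I$-good functions are tame is a consequence of a lemma of Darvas--Di Nezza--Lu \cite{DDNL}, which is used in a similar way in \cite{DX24,Xia22}. Other stability properties of $\I$-good singularities can be found in \cite{Xia26}.

\subsection{Limitations}

Our results concern the complex fibre only, and we do not construct the arithmetic intersection theory on mixed Shimura varieties envisaged in \cite{Xia22}. The b-divisors of a direct image are determined by a valuative formula, Proposition \ref{prop:val}; we do not express them by a Riemann--Roch formula in cohomology.

\subsection{Conventions}

Manifolds are connected, and each projective manifold carries a fixed K\"ahler form $\omega$. We put $\ddc=\frac{\mathrm i}{2\pi}\partial\bar\partial$, and $\log|z|^2$ has Lelong number $1$. The space $\PP E$ parametrizes lines in $E$. As in \cite{Xia22}, \emph{Griffiths positive} means semipositive: the logarithm of the dual norm is psh on the total space of $E^\vee$. Metrics are finite almost everywhere. Functions and metrics that agree almost everywhere are identified.

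\part{Direct images}\label{part:1}

\section{Preliminaries}

We recall the results that will be used. Let $X$ be a projective manifold of dimension $n$ and let $\theta$ be the Chern form of a smooth metric on a line bundle. For $\varphi\in\PSH(X,\theta)$, write $\theta_\varphi=\theta+\ddc\varphi$. Products are non-pluripolar \cite{BEGZ}. By the monotonicity theorem \cite{WN19}, $\varphi\le\psi+C$ implies $\int_X\theta_\varphi^n\le\int_X\theta_\psi^n$.

The envelope $P[\varphi]_\I\in\PSH(X,\theta)$ is less singular than $\varphi$. It has the same generic Lelong number $\nu(\varphi,G)$ along every prime divisor $G$ over $X$ \cite{DX22}. The potential $\varphi$ is \emph{$\I$-good} if
\[
\int_X\theta_\varphi^n=\int_X\theta_{P[\varphi]_\I}^n>0.
\]
This does not depend on $\theta$ as long as the mass is positive \cite{Xia22}, so it is a property of the quasi-psh function $\varphi$. If $\varphi$ is $\I$-good and $\theta_\varphi$ is a K\"ahler current, there are $\varphi_j\in\PSH(X,\theta)$ with analytic singularities which decrease to $\varphi$ and whose masses converge to the mass of $\varphi$ \cite{DX22,DX24}.

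\begin{lemma}[{\cite[Lemma 4.3]{DDNL}}]\label{lem:DDNL}
Let $\varphi\le\psi$ be $\theta$-psh functions with masses $m>0$ and $m'$. If $b>1$ and $b^n(m'-m)<m'$, then some $\chi\in\PSH(X,\theta)$ satisfies $\chi\le b\varphi-(b-1)\psi$.
\end{lemma}

A Griffiths positive bundle $\hat E$ is $\I$-good if the potential of $\hat\cO(1)$ on $\PP E^\vee$ is $\I$-good. For a line bundle with a psh metric, $\mathbb D(\hat L)$ is the b-divisor whose component on a model $\pi\colon X'\to X$ is the class of $\pi^*L-\sum_G\nu(h,G)G$. The precise form of \eqref{eq:CW} is the following.

\begin{theorem}[\cite{Xia22}]\label{thm:Xia}
Let $\hat E_1,\dots,\hat E_k$ be $\I$-good Griffiths positive bundles on $X$ of ranks $r_1,\dots,r_k$, and let $\sum a_j=n$. Let $\mathbb D_j$ be the b-divisor of the pull-back of $\hat\cO_{\PP E_j^\vee}(1)$ to $\PP E_1^\vee\times_X\dots\times_X\PP E_k^\vee$. Then
\[
\int_X s_{a_1}(\hat E_1)\cdots s_{a_k}(\hat E_k)=(-1)^n\bigl(\mathbb D_1^{a_1+r_1-1}\cdots\mathbb D_k^{a_k+r_k-1}\bigr).
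\]
\end{theorem}

We will also use Skoda's uniform integrability theorem: there are $a,C>0$ such that $\int_Xe^{-a(\rho-\sup\rho)}\omega^n\le C$ for all $\rho\in\PSH(X,\omega)$.

\section{Tame functions}

\begin{definition}
A \emph{model function} on $X$ is a function
\[
v=\frac1m\log\frac{\sum_i|f_i|^2}{\sum_j|g_j|^2}+O(1),
\]
where $m\ge1$ is an integer and the $f_i,g_j$ are finitely many non-zero rational functions.
\end{definition}

Model functions form a $\mathbb Q$-vector space, closed under maxima and under pull-back by dominant rational maps. They are exactly the functions which, on some modification, have the form $\sum b_i\log|s_i|^2+O(1)$. Here $b_i\in\mathbb Q$, the $s_i$ define the components of a simple normal crossing (snc) divisor, and the norms are smooth. Indeed, one direction is resolution of singularities, and for the other one writes a divisor as a difference of very ample ones. In particular, potentials with analytic singularities are model functions. So is $\log|s|^2$, for a non-zero rational section $s$ of a vector bundle with a smooth metric.

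\begin{definition}
Put $\cP(X)=\{\rho\in\PSH(X,\omega):\rho\le0\}$. For a measurable function $u$, set
\[
\|u\|=\inf\{\epsilon>0:|u|\le-\epsilon\rho\text{ for some }\rho\in\cP(X)\}.
\]
We say $u$ is \emph{tame} if $\|u-v_j\|\to0$ for some model functions $v_j$. We say $u$ is \emph{almost model} if $\|u-v\|=0$ for some model function $v$.
\end{definition}

Since $\cP(X)$ is convex, $\|\cdot\|$ satisfies the triangle inequality. It vanishes on bounded functions. It is finite on model functions, hence on tame functions. Tame functions form a real vector space.

\begin{lemma}\label{lem:push}
Let $f\colon X\to Y$ be a surjective morphism of relative dimension $d$. There is $C>0$ such that, for each $\rho\in\cP(X)$, some $\rho'\in\cP(Y)$ satisfies $f_*(\rho\,\omega^d)\ge C\rho'$. If $d=0$, then also $\rho\ge Cf^*\rho'$.
\end{lemma}

\begin{proof}
Write the closed positive $(1,1)$-current $f_*\omega^{d+1}$ as $\alpha+\ddc\psi$, with $\alpha$ smooth and $\psi\le0$. Choose $C$ with $\alpha\le C\omega_Y$. Since $\ddc f_*(\rho\,\omega^d)\ge-f_*\omega^{d+1}$, we may take $\rho'=C^{-1}(f_*(\rho\,\omega^d)+\psi)$. If $d=0$, then $\rho\ge f^*f_*\rho$ because $\rho\le0$.
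\end{proof}

Clearly $\|f^*u\|\le C\|u\|$ for a surjective morphism $f$. Together with the lemma, this shows that the seminorms on two birational models are equivalent. Being tame or almost model is therefore a birational notion, preserved by dominant pull-backs.

For a model function $v$, let $\nu(v,G)$ be its logarithmic coefficient along a prime divisor $G$ over $X$. If $|v|\le-\epsilon\rho$, then $|\nu(v,G)|\le\epsilon\nu(\rho,G)$, and $\nu(\rho,G)$ is bounded on $\cP(X)$. Thus $\nu(\cdot,G)$ extends by continuity to tame functions, and the same inequality holds for them. On a tame quasi-psh function it is the generic Lelong number.

\begin{lemma}\label{lem:dom}
Let $\varphi,\psi$ be quasi-psh functions with the same generic Lelong numbers along all prime divisors over $X$. If $v$ is a model function and $\varphi\le v$, then $\psi\le v+C$.
\end{lemma}

\begin{proof}
Pass to a modification on which $v=\sum b_i\log|s_i|^2+O(1)$. The Lelong number of $\varphi$, hence of $\psi$, along $\{s_i=0\}$ is at least $b_i$. By Siu's decomposition, $\psi-\sum b_i\log|s_i|^2$ is quasi-psh, so it is bounded above.
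\end{proof}

\begin{theorem}\label{thm:tame}
A quasi-psh function $\varphi$ is $\I$-good if and only if it is tame.
\end{theorem}

\begin{proof}
Choose a K\"ahler form $\theta$ in an integral class such that $\theta_\varphi$ is a K\"ahler current.

Suppose that $\varphi$ is $\I$-good, and take the approximations $\varphi_j$ recalled above. We may assume $\varphi_j\le0$. Given $b>1$, Lemma \ref{lem:DDNL} gives, for large $j$, a $\theta$-psh function $\chi\le0$ with $\chi\le b\varphi-(b-1)\varphi_j$. Then
\[
0\ge\varphi-\varphi_j\ge b^{-1}(\chi-\varphi_j)\ge b^{-1}\chi.
\]
Hence $\|\varphi-\varphi_j\|\to0$.

Conversely, suppose that $\varphi$ is tame and put $\psi=P[\varphi]_\I$. Let $|\varphi-v|\le-\epsilon\rho$, with $v$ a model function and $\rho\in\cP(X)$. Since $\varphi+\epsilon\rho\le v$, Lemma \ref{lem:dom} gives $\psi+\epsilon\rho\le v+C$. Thus $\psi+2\epsilon\rho\le\varphi+C$. By monotonicity,
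\[
\int_X(\theta_\varphi+2\epsilon\omega)^n\ge\int_X(\theta_\psi+2\epsilon\omega_\rho)^n\ge\int_X\theta_\psi^n.
\]
Letting $\epsilon\to0$ shows that $\varphi$ and $\psi$ have the same mass.
\end{proof}

\section{Fibre integrals}

In this section, $f\colon X\to Y$ is a surjective morphism of projective manifolds of relative dimension $d$, and $n=\dim X$. For a function $u$ on $X$, put
\[
J(u)(y)=\log\int_{X_y}e^u\,\omega^d.
\]
The operator $J$ is increasing, and it is convex by H\"older's inequality. We have
\[
\omega^d\wedge f^*\omega_Y^{n-d}=e^{j_f}\omega^n,
\]
where $j_f=\log|\Lambda^{n-d}\mathrm df|^2+O(1)$ is a model function. Hence replacing $f$ by a birationally equivalent morphism changes the measures on the general fibres by the exponential of a model function.

\subsection{Model functions}

\begin{lemma}\label{lem:sup}
Let $w$ be a model function on $X$, and let $S(y)$ be its essential supremum on $X_y$. If $S<\infty$ almost everywhere, then $S$ is a model function.
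\end{lemma}

\begin{proof}
Up to a bounded term and a positive rational factor, $w$ is a finite maximum of functions $-\log|g|^2$, where $g\colon X\dashrightarrow\mathbb C^k$ is rational. It suffices to treat one of them. For general $y$, the closure $V_y\subset\PP^k$ of $g(X_y)$ is a cycle of fixed dimension $e$ and fixed degree, whose Chow form depends rationally on $y$. Moreover, $S(y)=-2\log\dist(0,V_y)$.

The Chow form $R$ of such a cycle $V$ is a polynomial in $e+1$ affine functions $c_i+\ell_i(z)$. Let $R_j$ be its part of degree $j$ in $(c_0,\dots,c_e)$. Then $R_0\ne0$ if and only if $0\notin V$. We claim that
\begin{equation}\label{eq:chow}
\dist(0,V)^{-1}\asymp\max_{j\ge1}\bigl(|R_j|/|R_0|\bigr)^{1/j}.
\end{equation}
Both sides are divided by $t>0$ when $V$ is replaced by $tV$. So it suffices to bound each side when the other is at most $1$. The conditions $\dist(0,V)\ge1$ and $\max_j|R_j|\le|R_0|$ each define a compact subset of the Chow variety consisting of cycles that avoid $0$. Both sides are bounded on any such subset. This proves \eqref{eq:chow}, and the lemma follows.
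\end{proof}

We next fix some notation. By weak toroidalization \cite{AK00,ADK13}, after modifying $X$ and $Y$ we may assume the following. There are snc divisors $D=\sum D_i$ on $X$ and $B$ on $Y$, with $f^{-1}(B)\subset D$, such that
\begin{equation}\label{eq:logsm}
\mathrm df\colon T_X(-\log D)\longrightarrow f^*T_Y(-\log B)
\end{equation}
is surjective. The divisor $D$ can be made to contain the preimage of any given proper Zariski closed subset. Each $D_i$ either dominates $Y$ or lies over $B$. We call this a \emph{toroidal model}.

Choose defining sections with $|s_i|,|s_B|\le1$, and put $s_D=\prod s_i$. The metric
\[
\omega_{\log}=\omega+\sum_i\mathrm i\,\partial\log|s_i|^2\wedge\bar\partial\log|s_i|^2
\]
on $X\setminus D$ is complete. It is uniformly equivalent to the Euclidean metric in the charts obtained by taking logarithms of the coordinates that define $D$. Its volume form is comparable to $\mathrm dV_X=|s_D|^{-2}\omega^n$. The same applies to $Y\setminus B$. Let $\lambda_y=\mathrm dV_X/f^*\mathrm dV_Y$ be the resulting measure on $X_y\setminus D$. By \eqref{eq:logsm} and compactness, $\lambda_y\asymp\omega_{\log}^d|_{X_y}$, uniformly in $y\notin B$.

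\begin{proposition}\label{prop:modelint}
Let $v$ be a model function such that $J(v)<\infty$ on a set of positive measure. There are model functions $S,S'$ on $Y$ such that, for every $\delta\in(0,1)$,
\begin{equation}\label{eq:modelint}
S-C\le J(v)\le S+\delta S'+C_\delta.
\end{equation}
In particular, $J(v)$ is almost model.
\end{proposition}

\begin{proof}
Pass to a toroidal model on which $e^v\omega^d\asymp e^w\lambda_y$, with $w=\sum b_i\log|s_i|^2$. The finiteness assumption forces $b_i>0$ whenever $D_i$ dominates $Y$. Hence $S(y)=\sup_{X_y}w$ is finite for $y\notin B$. It is a model function by Lemma \ref{lem:sup}.

Let $W_y$ be the preimage of the unit ball around $y$ for the logarithmic metric on $Y\setminus B$. Choose a smooth splitting of \eqref{eq:logsm} over $X$, and use it to lift paths. Transport along a path of length at most $1$ changes $w$ by a bounded amount and $\lambda_y$ by a bounded factor. Indeed, for a smooth logarithmic vector field, the derivative of $w$ and the divergence with respect to the logarithmic volume form extend smoothly across the boundary. Since unit balls have volumes bounded above and below, we obtain
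\[
e^{J(v)(y)}\asymp\int_{W_y}e^w\,\mathrm dV_X,\qquad\sup_{W_y}w=S(y)+O(1).
\]

Both $f$ and $w$ are Lipschitz for the logarithmic metrics. So $W_y$ contains a ball of fixed radius around each point of $X_y\setminus D$, and $w$ has bounded oscillation on this ball. This gives $J(v)\ge S-C$.

For the upper bound, choose $N$ such that $w'=w+Nf^*\log|s_B|^2$ has a positive coefficient along every $D_i$. Then $\int_Xe^{\delta w'}\mathrm dV_X<\infty$ for each $\delta>0$, and
\[
\int_{W_y}e^w\,\mathrm dV_X\le Ce^{(1-\delta)S(y)}|s_B(y)|^{-2N\delta}\int_Xe^{\delta w'}\,\mathrm dV_X.
\]
This is \eqref{eq:modelint} with $S'=-S-N\log|s_B|^2$.
\end{proof}

\subsection{Tame functions}

The toroidal model above depends on $v$. To pass to a limit, we need an estimate that does not.

\begin{lemma}\label{lem:skoda}
There are $a,C>0$ with the following property. For every $\rho\in\cP(X)$, the function $e^{-a\rho}$ is integrable on $X$, and $J(-a\rho)\le-C\rho'$ for some $\rho'\in\cP(Y)$.
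\end{lemma}

\begin{proof}
Choose a dominant generically finite rational map $\pi\colon X\dashrightarrow Y\times\PP^d$ over $Y$. Lemma \ref{lem:push}, applied to a resolution of $\pi$, gives $\rho\ge C_1\pi^*\rho_1$ with $\rho_1\in\cP(Y\times\PP^d)$ and $C_1$ independent of $\rho$.

On the fibres, write $\omega^d=e^v\pi^*\omega_{\mathrm{FS}}^d$, where $v$ is a model function. Fix a rational $p>1$ such that $e^{(p-1)v}$ is integrable on $X$, and let $q$ be the conjugate exponent. H\"older's inequality gives
\[
J(-a\rho)(y)\le\frac1pJ((p-1)v)(y)+\frac1q\log\Bigl(\deg\pi\int_{\PP^d}e^{-aqC_1\rho_1(y,\cdot)}\,\omega_{\mathrm{FS}}^d\Bigr).
\]
The first term is independent of $\rho$, and has finite seminorm by Proposition \ref{prop:modelint}. For small $a$, Skoda's theorem on $\PP^d$ bounds the second term by
\[
C-aC_1\sup_{\PP^d}\rho_1(y,\cdot)\le C-aC_1\int_{\PP^d}\rho_1(y,\cdot)\,\omega_{\mathrm{FS}}^d.
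\]
We conclude by Lemma \ref{lem:push} for the projection $Y\times\PP^d\to Y$. The first assertion is Skoda's theorem on $X$.
\end{proof}

\begin{theorem}\label{thm:int}
Let $u$ be tame on $X$. Assume that $J(pu)<\infty$ on a set of positive measure for some $p>1$. Then $J(u)$ is tame on $Y$. If $u$ is almost model, so is $J(u)$.
\end{theorem}

\begin{proof}
Fix a rational $p_1\in(1,p)$, with conjugate exponent $q_1$. Let $a$ be as in Lemma \ref{lem:skoda}, and put $a'=a/(2q_1)$.

\textbf{Step 1}. We show that there is $C>0$ such that
\begin{equation}\label{eq:unif}
\|J(u-a'\rho)-J(u)\|\le C\qquad\text{for all }\rho\in\cP(X).
\end{equation}
Choose a model function $v_0$ and $\rho_0\in\cP(X)$ with $|u-v_0|\le-\epsilon_0\rho_0$, where
\[
\epsilon_0\le\min\Bigl\{a',\frac{a(p-p_1)}{pp_1}\Bigr\}.
\]
We have $p_1v_0\le p_1u-p_1\epsilon_0\rho_0$. So H\"older's inequality and Lemma \ref{lem:skoda} show that $J(p_1v_0)<\infty$ on a set of positive measure. By Proposition \ref{prop:modelint}, $J(p_1v_0)$ has finite seminorm. Since $q_1(\epsilon_0+a')\le a$, Lemma \ref{lem:skoda} gives
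\[
J(u-a'\rho)\le\frac1{p_1}J(p_1v_0)+\frac1{q_1}J\bigl(-q_1(\epsilon_0\rho_0+a'\rho)\bigr)\le-C\rho',
\]
with $\rho'\in\cP(Y)$ and $C$ independent of $\rho$. On the other hand, $\|u\|<\infty$, so Jensen's inequality and Lemma \ref{lem:push} give $J(u)\ge C\rho''$ for some $\rho''\in\cP(Y)$. As $J(u)\le J(u-a'\rho)$, both functions are finite almost everywhere and \eqref{eq:unif} follows.

\textbf{Step 2}. Given $\delta\in(0,1)$, choose a model function $v$ and $\rho\in\cP(X)$ with $|u-v|\le-\delta a'\rho$. For almost every $y$, the function $g(t)=J(u-ta'\rho)(y)$ is convex and increasing, and
\[
g(-\delta)\le J(v)(y)\le g(\delta).
\]
By convexity, both $g(\delta)-g(0)$ and $g(0)-g(-\delta)$ are at most $\delta(g(1)-g(0))$. Hence \eqref{eq:unif} yields
\[
\|J(v)-J(u)\|\le C\delta.
\]
The function $J(v)$ is almost model by Proposition \ref{prop:modelint}, so $J(u)$ is tame. If $u$ is almost model, the same $v$ serves for all $\delta$.
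\end{proof}

\subsection{Lelong numbers}

For a prime divisor $G$ over $X$, let $A_X(G)$ be its log discrepancy, and put $\kappa(G)=A_X(G)+\nu(j_f,G)$. Note that $\kappa\ge A_X$.

\begin{proposition}\label{prop:val}
Let $u$ be as in Theorem \ref{thm:int}, and let $F\subset Y$ be a prime divisor. Then
\[
\nu(J(u),F)+1=\inf_G\frac{\nu(u,G)+\kappa(G)}{\ord_G(f^*F)},
\]
where $G$ runs over the prime divisors over $X$ whose image in $Y$ is $F$.
\end{proposition}

\begin{proof}
Denote the right-hand side by $R(u)$. First let $u=v$ be a model function, and let $t$ be a local equation of $F$ at a general point. By \eqref{eq:modelint}, the supremum of the numbers $c$ for which $e^{J(v)}|t|^{-2c}$ is integrable near this point is $\nu(J(v),F)+1$. By Fubini's theorem, this integrability is equivalent to that of $e^{v+j_f}|f^*t|^{-2c}$ near the fibre. On a log resolution, the divisors dominating $Y$ impose no condition, since $J(v)<\infty$. The divisors with image $F$ give the threshold $R(v)$.

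For general $u$, we use the notation of the preceding proof. The functional $R$ is concave and increasing in the numbers $\nu(u,G)$. The integrability of $e^{-a\rho}$ gives $a\,\nu(\rho,G)\le\kappa(G)$ for all $\rho\in\cP(X)$. Therefore
\[
\nu(u,G)-a'\nu(\rho,G)+\kappa(G)\ge\nu(v_0,G)+\kappa(G)/p_1.
\]
So $R(u-a'\rho)\ge R(p_1v_0)/p_1>-\infty$, uniformly in $\rho$. The argument of Step 2, with concavity in place of convexity, gives $|R(v)-R(u)|\le C\delta$. We conclude by letting $\delta\to0$.
\end{proof}

\section{Metrics on direct images}

\subsection{Dual norms}

A fibre integral gives the norm on a direct image, whereas $\I$-goodness concerns the dual norm. We pass from one to the other by integrating again.

\begin{lemma}\label{lem:dual}
Let $E$ be a vector bundle of rank $r$ on $Y$ with a smooth Hermitian norm $N_0$, and let $\tau\in(0,1]$. Let $N$ be a function on $E$ which, on almost every fibre, is continuous, positive away from $0$, and satisfies
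\[
N(cs)=|c|N(s),\qquad N(s+s')^\tau\le N(s)^\tau+N(s')^\tau.
\]
Assume that $\log(N/N_0)$ is tame on $\PP E$. Let $T\to Y$ be a surjective morphism from a projective manifold, and let $\xi$ be a non-zero rational section of the pull-back of $E^\vee$ to $T$. Then $\log N^\vee(\xi)$ is tame on $T$, where $N^\vee(\xi)=\sup_{s\ne0}|\xi(s)|/N(s)$.

The same holds with ``almost model'' in place of ``tame''.
\end{lemma}

\begin{proof}
Let $K$ be the unit ball of $N$ in a fibre. By Carath\'eodory's theorem, its convex hull lies in $(2r+1)^{1/\tau}K$. By John's theorem, $K$ therefore lies between two homothetic ellipsoids centred at $0$, whose ratio depends only on $r$ and $\tau$. It follows that
\[
N^\vee(\xi)^2\asymp\frac{\int_K|\xi|^2}{\int_K1}
\asymp\frac{\int_{\PP E_y}|\xi(s)|^2N_0(s)^{-2}\,(N/N_0)^{-2r-2}\,\omega_{\mathrm{FS}}^{r-1}}{\int_{\PP E_y}(N/N_0)^{-2r}\,\omega_{\mathrm{FS}}^{r-1}}.
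\]
The logarithms of both integrands are tame on $T\times_Y\PP E$, and are bounded above on almost every fibre over $T$. Apply Theorem \ref{thm:int} to the projection onto $T$.
\end{proof}

\subsection{Adjoint bundles}

Let $\hat L=(L,h)$ be a line bundle on $X$ with a psh metric, and let $\varphi$ be its potential with respect to a smooth metric. Assume that
\[
\mathcal E=f_*(K_{X/Y}\otimes L\otimes\I(h))\ne0.
\]
By \cite{PT18} and \cite[Theorem 21.1]{HPS18}, $\mathcal E$ has a Griffiths positive metric $H$, given on almost every fibre by $|s|_H^2=\int_{X_y}|s|_h^2$.

A \emph{model} of $(\mathcal E,H)$ is a vector bundle $E$ on a smooth projective modification of $Y$, identified with $\mathcal E$ on a dense Zariski open set, on which $H$ is Griffiths positive. Models exist. Indeed, choose a modification $\mu$ such that $\mu^*\mathcal E^\vee/\mathrm{torsion}$ is locally free, and take this sheaf as $E^\vee$. Its local sections have locally bounded norms, so the logarithm of the dual norm extends as a psh function.

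\begin{theorem}\label{thm:L2}
If $\hat L$ is $\I$-good, then every model of $(\mathcal E,H)$ is $\I$-good. If $\varphi$ is almost model, so is the potential of $\hat\cO(1)$ on $\PP E^\vee$.
\end{theorem}

\begin{proof}
The integrals defining $H$ are birationally invariant. After modifying $X$ and $Y$, we may thus assume that $E$ is a vector bundle on $Y$, generically identified with a subsheaf of $f_*(K_{X/Y}\otimes L)$.

Consider the morphism $X\times_Y\PP E\to\PP E$. Its source is a projective bundle over $X$, so it is a projective manifold. On the fibre over $(y,[s])$ we can write
\[
|s|_h^2/N_0(s)^2=e^{v-\varphi}\,\omega^d.
\]
Here $v$ is a model function on $X\times_Y\PP E$, because the evaluation of $s$ is a non-zero rational section of a line bundle. The function $v-\varphi$ is tame by Theorem \ref{thm:tame}.

For almost every $(y,[s])$, the function $e^{v-\varphi}$ is integrable on the fibre. By the strong openness theorem \cite{GZ15a}, it is then in $L^p$ for some rational $p>1$. By countability, one value of $p$ works on a set of positive measure. Theorem \ref{thm:int} shows that $\log(|s|_H/N_0(s))$ is tame on $\PP E$.

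Now apply Lemma \ref{lem:dual} with $T=\PP E^\vee$ and with $\xi$ a rational section of $\cO(-1)$. Since $\log N_0^\vee(\xi)$ is a model function, the potential of $\hat\cO(1)$ is tame. It is quasi-psh, hence $\I$-good by Theorem \ref{thm:tame}. Each step preserves almost model functions.
\end{proof}

\subsection{Pluricanonical bundles}

Let $m\ge1$. Assume that $\mathcal E_m=f_*(K_{X/Y}^m\otimes L)\ne0$, and that $e^{-\varphi/m}$ is integrable on almost every fibre. The Narasimhan--Simha pseudonorm and the relative $m$-Bergman kernel are
\[
N_m(s)=\Bigl(\int_{X_y}|s|_h^{2/m}\Bigr)^{m/2},\qquad B_m(x)=\sup_{s\ne0}\frac{|s(x)|^2}{N_m(s)^2}.
\]
By \cite{BP08,PT18}, $B_m^{-1}$ is a psh metric on $K_{X/Y}^m\otimes L$. The P\u aun--Takayama metric on $\mathcal E_m$ is the $L^2$ metric attached to the psh metric
\[
h_m=B_m^{-(m-1)/m}\,h^{1/m}
\]
on $K_{X/Y}^{m-1}\otimes L$. The adjoint direct image of $h_m$ agrees generically with $\mathcal E_m$ \cite{PT18}.

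\begin{theorem}\label{thm:NS}
If $\hat L$ is $\I$-good, then so are $B_m^{-1}$ and every model of $\mathcal E_m$ with the P\u aun--Takayama metric. If $\varphi$ is almost model, so are the corresponding potentials.
\end{theorem}

\begin{proof}
Choose a vector bundle $E$ on $Y$ which agrees generically with $\mathcal E_m$. The density defining $N_m$ on $X\times_Y\PP E$ is $e^{v-\varphi/m}$, with $v$ a model function. By openness, it is in some $L^p$, $p>1$, on almost every fibre. As before, Theorem \ref{thm:int} shows that $\log(N_m/N_0)$ is tame.

Apply Lemma \ref{lem:dual} with $\tau=\min\{1,2/m\}$ and $T=X$, taking for $\xi$ the evaluation map in a rational trivialization of $K_{X/Y}^m\otimes L$. It shows that the potential of $B_m^{-1}$ is tame. The potential of $h_m$ is then tame as well. We conclude by Theorems \ref{thm:tame} and \ref{thm:L2}.
\end{proof}

\begin{corollary}\label{cor:CW}
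Let $\hat E_1,\dots,\hat E_k$ be models, on a common modification of $Y$, of direct images as in Theorems \ref{thm:L2} and \ref{thm:NS}. They may come from different morphisms and different $\I$-good line bundles $\hat L_j$. Then \eqref{eq:CW} holds for every Chern polynomial $P$ of degree $\dim Y$.

Its value depends on the metrics of the $\hat L_j$ only through their generic Lelong numbers along prime divisors on modifications. If these metrics have analytic singularities and $P$ has rational coefficients, the value is rational.
\end{corollary}

\begin{proof}
The formula is Theorem \ref{thm:Xia}. Up to bounded terms, the potentials of the bundles $\hat\cO(1)$ were obtained from those of the $\hat L_j$ by dominant pull-backs, linear combinations with model functions, and the operator $J$. The Lelong numbers of a dominant pull-back of a tame function are determined by those of the function, since a divisorial valuation restricts to a divisorial or trivial one. Proposition \ref{prop:val}, applied on all modifications, does the same for $J$. This proves the second assertion.

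In the case of analytic singularities, all the potentials are almost model. The b-divisors in Theorem \ref{thm:Xia} are then Cartier, with rational classes.
\end{proof}

\section{Relative K\"ahler--Einstein metrics}

Assume that the general fibre of $f$ is connected and of general type, with $d\ge1$. A general fibre $X_y$ carries a unique psh weight $\phi_y$ on $K_{X_y}$ with minimal singularities such that
\[
(\ddc\phi_y)^d=e^{\phi_y}.
\]
Every psh weight $\psi$ with $(\ddc\psi)^d\ge e^\psi$ satisfies $\psi\le\phi_y$; see \cite[Section 6]{BEGZ} for both facts. By Cao--Guenancia--P\u aun \cite{CGP21}, the $\phi_y$ define a psh weight $\phi$ on $K_{X/Y}$.

\begin{theorem}\label{thm:KE}
The metric $e^{-\phi}$ on $K_{X/Y}$ is $\I$-good.
\end{theorem}

\begin{proof}
The measures $e^{\phi_y}$ are birationally invariant, so a birational modification of $f$ changes the potential by a model function. By Theorem \ref{thm:tame}, we may work on a toroidal model. Let $\phi_0$ be the smooth weight on $K_{X/Y}$ for which
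\[
\lambda_y=e^{\phi_0+\ell},\qquad\ell=f^*\log|s_B|^2-\log|s_D|^2.
\]
Choose an ample divisor $A$ on $Y$ such that $K_{X/Y}+f^*(A-B)$ is big, and a K\"ahler form $\theta_A\in c_1(A)$. Put
\[
\theta=\ddc\phi_0+f^*\theta_A,\qquad\varphi=\phi-\phi_0\in\PSH(X,\theta),\qquad\psi=P[\varphi]_\I.
\]

\textbf{Step 1}. We show that $\psi\le\ell+C$. On $X\setminus D$ we have $\ddc(\varphi-\ell)\ge-C\omega_{\log}$. The integral $\int_{X_y}e^{\varphi-\ell}\lambda_y$ is the volume of $K_{X_y}$, which is constant for almost every $y$. Hence $e^{\varphi-\ell}$ has uniformly bounded integrals over the unit balls of $\omega_{\log}$. The mean value inequality in logarithmic charts gives $\varphi\le\ell+C$. Now apply Lemma \ref{lem:dom}.

\textbf{Step 2}. We construct a subsolution. By the choice of $A$, there is $\chi_0\in\PSH(X,\theta)$ such that $\theta_{\chi_0}$ is a K\"ahler current and
\[
\chi_0\le f^*\log|s_B|^2=\ell+\log|s_D|^2.
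\]
Fix $\epsilon\in(0,1)$ and put $\beta=\epsilon/d$. The constants below may depend on $\epsilon$, but not on $y$. Outside $D$,
\[
\ddc|s_i|^{2\beta}\ge\frac{\beta^2}{2\pi}|s_i|^{2\beta}\,\mathrm i\,\partial\log|s_i|^2\wedge\bar\partial\log|s_i|^2-C\omega.
\]
So for small $c>0$, the function $\chi=\chi_0+c\sum_i|s_i|^{2\beta}$ defines a K\"ahler current with $\theta_\chi\ge c'|s_D|^{2\beta}\omega_{\log}$ outside $D$.

Set $\psi_\epsilon=(1-\epsilon)\psi+\epsilon\chi$. By Step 1, $\psi_\epsilon\le\ell+\epsilon\log|s_D|^2+C$. On almost every fibre we therefore have
\[
(\theta_{\psi_\epsilon}|_{X_y})^d\ge c''|s_D|^{2\epsilon}\lambda_y\ge e^{\phi_0+\psi_\epsilon-C'}.
\]
It follows that $\psi_\epsilon-C'\le\varphi$ on almost every fibre, hence on $X$. By monotonicity,
\[
\int_X\theta_\varphi^n\ge(1-\epsilon)^n\int_X\theta_\psi^n+\epsilon^n\int_X\theta_\chi^n>0.
\]
Letting $\epsilon\to0$ proves the theorem.
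\end{proof}

\part{Compactifications}\label{part:2}

\section{Extension across analytic subsets}

In this section, $X$ is a complex manifold of dimension $n$, $Z\subsetneq X$ is a closed analytic subset, and $U=X\setminus Z$. Metrics on $U$ are smooth. A positive bundle $\hat F$ on $U$ has \emph{finite mass} if $c_1(\hat F)$ has locally finite mass near every point of $Z$. Let $\cB(F^\vee)$ be the sheaf on $X$ whose sections over $V$ are the holomorphic sections of $F^\vee$ over $V\setminus Z$ with norm locally bounded on $V$.

\begin{proposition}\label{prop:nak}
If $\hat F$ is Nakano semipositive and has finite mass, then $\cB(F^\vee)$ is a reflexive coherent sheaf.
\end{proposition}

\begin{proof}
Let $r$ be the rank of $F$. We work on a small coordinate ball $\Omega$, and put $\Omega^*=\Omega\setminus Z$. Let $\mathcal H$ be the Hilbert space of holomorphic sections of $F$ on $\Omega^*$ which are square integrable for the Lebesgue measure.

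For $x\in\Omega^*$ and $e\in F_x$, there is $s\in\mathcal H$ with
\begin{equation}\label{eq:OT}
s(x)=e,\qquad\|s\|_{L^2}\le C|e|,
\end{equation}
where $C$ depends only on $\Omega$. To see this, remove from $\Omega$ a hypersurface which contains $Z\cap\Omega$ and misses $x$. Apply the Ohsawa--Takegoshi theorem for Nakano semipositive bundles (see \cite{GZ15b}) on the resulting Stein domain. The $L^2$ section obtained extends holomorphically to $\Omega^*$.

\textbf{Step 1}. We study determinants of sections. By Skoda's theorem \cite{Sko82}, the extension of $c_1(\hat F)$ by zero is closed. So $c_1(\hat F)=\ddc\psi$ on $\Omega^*$, with $\psi\le0$ psh on $\Omega$. Let $s_1,\dots,s_r\in\mathcal H$, and suppose that $\sigma=s_1\wedge\dots\wedge s_r\ne0$. By the Lelong--Poincar\'e formula, $\log|\sigma|^2+\psi$ is psh on $\Omega^*$. Moreover,
\[
(|\sigma|^2e^\psi)^{1/r}\le\sum_i|s_i|^2\in L^1.
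\]
By the mean value inequality, the left-hand side is $O(\dist(\cdot,Z)^{-2n})$, locally near $Z$. Fix a non-zero holomorphic function $g$ on $\Omega$ that vanishes on $Z$. Then
\[
u_\sigma=\log|\sigma|^2+\psi+nr\log|g|^2
\]
is locally bounded above on $\Omega$, so it extends to a psh function there.

\textbf{Step 2}. We extend $F$. By \eqref{eq:OT}, we can fix $s_1,\dots,s_r$ with $\sigma\ne0$. H\"ormander's estimates give a non-zero $q\in\cO(\Omega)$ such that $|q|^2e^{-u_\sigma}$ is locally integrable.

Every $s\in\mathcal H$ can be written as $\sum a_is_i$, with $a_i$ meromorphic on $\Omega^*$. By Cramer's rule, $a_i=\sigma_i/\sigma$, where $\sigma_i$ is again a determinant of elements of $\mathcal H$. If $a_i\ne0$, then
\[
|qa_i|^2=|q|^2e^{-u_\sigma}e^{u_{\sigma_i}}
\]
is locally integrable on $\Omega$. Hence $qa_i$ has no poles on $\Omega^*$, and it extends holomorphically to $\Omega$.

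Let $\mathcal G\subset\cO_\Omega^r$ be the subsheaf generated by all the vectors $(qa_1,\dots,qa_r)$. It is coherent by the strong Noetherian property. Since $\mathcal H$ generates $F$, we have $\mathcal G|_{\Omega^*}\cong F$. The local sections of $\mathcal G$ are locally square integrable.

\textbf{Step 3}. We show that $\cB(F^\vee)=\mathcal G^\vee$ on $\Omega$. Let $\xi$ be a section of $F^\vee$ on $V\setminus Z$. If $\xi$ is locally bounded on $V$, then its pairing with a local section of $\mathcal G$ is locally square integrable, so it extends across $Z$. Thus $\xi\in\mathcal G^\vee(V)$.

Conversely, let $\xi\in\mathcal G^\vee(V)$. The map $\mathcal H\to\cO(V)$, $s\mapsto\xi(s)$, has closed graph. For compact $K\subset V$ we therefore have $\sup_K|\xi(s)|\le C_K\|s\|_{L^2}$. By \eqref{eq:OT}, $|\xi|\le CC_K$ on $K\setminus Z$.
\end{proof}

\begin{theorem}\label{thm:ext}
Let $\hat E$ be a Griffiths positive bundle on $U$. The following are equivalent.
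\begin{enumerate}
\item $\hat E$ has finite mass.
\item $E^\vee$ extends to a reflexive coherent sheaf $\mathcal F$ on $X$ whose local sections have locally bounded norms.
\end{enumerate}
In this case, there is a reflexive coherent extension $\mathcal K$ of $E^\vee$ that contains every such $\mathcal F$.
\end{theorem}

\begin{proof}
Let $r$ be the rank of $E$. Assume (2), and take generically independent local sections $\xi_1,\dots,\xi_r$ of $\mathcal F$. The psh function $\log|\xi_1\wedge\dots\wedge\xi_r|^2$ is locally bounded above, so it extends across $Z$. Its $\ddc$ dominates $c_1(\hat E)$ on $U$. This proves (1).

Assume (1). Put $M=\det E$ and $F=E\otimes M$. Both bundles are Nakano semipositive, the second by the theorem of Demailly--Skoda \cite{DS80}. Both have finite mass, since $c_1(\hat F)=(r+1)c_1(\hat E)$. By Proposition \ref{prop:nak}, $\cB(M^\vee)$ is reflexive of rank one, hence invertible. So
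\[
\mathcal K=\cB(F^\vee)\otimes\cB(M^\vee)^{-1}
\]
is a reflexive coherent extension of $E^\vee$. A bounded section of $E^\vee$ sends $\cB(M^\vee)$ into $\cB(F^\vee)$, so it lies in $\mathcal K$. This gives the last assertion.

Let $D$ be the reduced divisorial part of $Z$, and put $\mathcal F=\mathcal K(-D)$. Locally, $\cB(M^\vee)^{-1}=\mathcal G^{\vee\vee}$, where $\mathcal G$ is the sheaf constructed for $M$ in the proof of Proposition \ref{prop:nak}. Outside an analytic subset $Z'\subset Z$ of codimension at least two in $X$, we have $\mathcal G=\mathcal G^{\vee\vee}$, and $Z$ is a smooth divisor $\{z_1=0\}$.

Near a point of $Z\setminus Z'$, a section $\eta$ of $\mathcal K$ is thus the product of a bounded section and a square integrable one. So $|\eta|^2$ is integrable, and it is psh off $Z$. Apply the mean value inequality on polydiscs with first radius $|z_1|/2$ and the other radii fixed. This gives $|z_1\eta|\le C$. Hence the logarithm of the norm of a local section of $\mathcal F$ extends as a psh function across $Z\setminus Z'$. It then extends across $Z'$ because of the codimension, so it is locally bounded above. This proves (2).
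\end{proof}

\section{Vector bundles on quasi-projective manifolds}

Let $U$ be a dense Zariski open subset of a projective manifold $X$ of dimension $n$. Following \cite{Xia22}, a Griffiths positive bundle on $U$ is \emph{compactifiable} if it extends to a vector bundle with a Griffiths positive singular metric on some smooth projective compactification of $U$.

\begin{theorem}\label{thm:GAGA}
A holomorphic vector bundle $\hat E$ on $U$ with a smooth Griffiths positive metric is compactifiable if and only if $\int_Uc_1(\hat E)\wedge\omega^{n-1}<\infty$. All compactifications induce the same algebraic structure on $E$.
\end{theorem}

\begin{proof}
Suppose that $\hat E$ is compactifiable. After a pull-back, we may assume that the compactification dominates $X$. Then $c_1(\hat E)$ is the restriction of a closed positive current on a compact manifold, so the integral is finite.

Conversely, suppose that the integral is finite, and take $\mathcal F$ as in Theorem \ref{thm:ext}. It is algebraic by GAGA. There is a smooth projective modification $\mu\colon X'\to X$, which is an isomorphism over $U$, such that $\mu^*\mathcal F/\mathrm{torsion}$ is locally free. Let $\bar E$ be its dual. The bundle $\bar E^\vee$ is locally generated by sections of bounded norm. Hence the logarithm of the dual norm extends as a psh function on its total space, and $\bar E$ is a compactification.

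Finally, any two compactifications can be pulled back to a common compactification of $U$. There, their duals are coherent subsheaves of the sheaf $\mathcal K$ of Theorem \ref{thm:ext}, and they agree with $\mathcal K$ on $U$. These inclusions are algebraic by GAGA, so the two algebraic structures on $E$ coincide.
\end{proof}

\end{document}
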